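\documentclass[12pt]{amsart}
\usepackage{amssymb,times,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\Stab}{Stab}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\title[Computability of stable commutator length]{Computability of stable commutator length\\ in mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that stable commutator length in a mapping class group, or in a braid group, can be computed to any prescribed accuracy, for all elements and all rational chains. Consequently one can compute the set of values that homogeneous quasi-homomorphisms of defect at most one take on finitely many given mapping classes. The same proof shows that, for each fibre genus, the asymptotic minimal base genus of surface bundles of large signature is a computable number.
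\end{abstract}

\maketitle

Polterovich and Rudnick~\cite{PR} proved that homogeneous quasi-homomorphisms separate the elements of $SL_2(\Z)$ as far as the conjugacy relations among their powers allow. Polterovich asked whether this remains true for surfaces of higher genus, and Endo and Kotschick found that it does not:

\begin{thm}[\cite{EK2}]
The mapping class group of a closed surface of genus $h\geq 2$ contains an element, no nonzero power of which is conjugate to its inverse, on which all homogeneous quasi-homomorphisms vanish.
\end{thm}

This leaves the problem of saying which values quasi-homomorphisms do take. The answer is encoded in the stable commutator length $\scl(g)=\lim\cl(g^n)/n$ and its extension to chains. Indeed, Bavard duality~\cite{Ba}, in the form given in~\cite[Theorem 2.79]{Cal}, says that
\begin{equation}\label{e:bavard}
\scl\Big(\sum a_ig_i\Big)=\frac12\sup_{\varphi}\sum a_i\varphi(g_i)\ ,
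\end{equation}
where $\varphi$ runs over the homogeneous quasi-homomorphisms of defect $D(\varphi)\leq1$. Both sides are infinite unless the chain is null-homologous.

Bestvina, Bromberg and Fujiwara~\cite{BBF} determined which mapping classes have positive stable commutator length, and proved that there is a gap above zero. Much less is known about the positive values. For a Dehn twist on a closed surface, the subject of a problem of Mess~\cite[Problem 2.13]{Ki}, there is the lower bound $1/(18h-6)$ of~\cite{EK1,Kor}, and there are upper bounds, see~\cite{Mon}. In genus at least two, a twist along a boundary component has the value $1/2$ by~\cite{BKM}.

In any recursively presented group one can approach $\scl(g)$ from above by searching for commutator identities. But the search gives no indication of when to stop, and Heuer~\cite{He} showed that its limit can be an uncomputable number. The basic positive result is due to Calegari:

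\begin{thm}[\cite{CalF}]\label{t:free}
In a free group the stable commutator length of every null-homologous rational chain is rational, and there is an algorithm that computes it.
\end{thm}

Chen~\cite{Ch} extended this to a class of graphs of groups. These arguments use splittings of the group, and to our knowledge no algorithm for mapping class groups of higher genus has appeared, even an approximate one. The aim of this paper is to supply one.

\begin{thm}\label{t:main}
Let $G$ be the mapping class group of a compact connected oriented surface of genus $h$ with $p$ marked points and $q$ boundary components, where $3h-3+p+q\geq2$. There is an algorithm which, given words $g_1,\ldots,g_s$ in the generators of $G$, rational numbers $a_1,\ldots,a_s$ and a rational $\epsilon>0$, decides whether $\scl(\sum a_ig_i)$ is finite, and if so computes it with error at most $\epsilon$. The same holds for the central extension of the mapping class group of a closed surface of genus $h\geq2$ defined by Meyer's signature cocycle.
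\end{thm}

Here the boundary is fixed pointwise, and the marked points may be either fixed or permuted. So the theorem includes the braid groups and pure braid groups on at least four strands. The groups excluded by the inequality are virtually products of free and Abelian groups, and belong to the setting of Theorem~\ref{t:free}.

For $h\geq3$ let $\gamma_h(n)$ be the least genus of the base of a surface bundle with fibre genus $h$ and signature $4n$. Determining its growth is a second problem of Mess~\cite[Problem 2.18]{Ki}; for estimates see~\cite{EKKOS,Mon}.

\begin{cor}\label{c:main}
Let $G$ be the mapping class group of a closed surface of genus $h\geq2$.
\begin{enumerate}
\item Given $g_1,\ldots,g_s\in G$, one can compute the convex set
$$
\{(\varphi(g_1),\ldots,\varphi(g_s))\mid\varphi\text{ homogeneous},\ D(\varphi)\leq1\}\subset\R^s
$$
to any accuracy in the Hausdorff metric.
\item Given $g\in[G,G]$ and $\epsilon>0$, one can compute $n_0$ such that $\cl(g^n)/n\leq\scl(g)+\epsilon$ for all $n\geq n_0$.
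\item The stable commutator length of every Dehn twist is a computable real number. So is $\lim\gamma_h(n)/n$, if $h\geq3$.
\end{enumerate}
\end{cor}

Indeed, by~\eqref{e:bavard} the support function of the set in (1) is $2\scl(\sum a_ig_i)$. This is a finite seminorm, because $H_1(G;\Q)=0$, and it is enough to evaluate it on a fine rational net. For (2), the theorem lets us search for an expression of some $g^m$ as a product of $c$ commutators with $c/m\leq\scl(g)+\epsilon/2$, and then $\cl(g^n)\leq nc/m+m\cl(g)$. For (3), if $z$ generates the kernel of Meyer's extension~\cite{Me}, then $\gamma_h(n)=\cl(z^{4n})$, so the limit is $\scl(z^4)$.

To see what has to be done, think of a commutator identity as a surface bundle over a base surface. We need a computable bound for the size of an almost optimal one. For a hyperbolic target group one could give the base a cell structure with short labels, whose size is proportional to the Euler characteristic. In a mapping class group, commuting subgroups stand in the way. Over one part of the base the monodromy may act on two disjoint subsurfaces of the fibre, and the cell structures that make the two actions short may be unrelated. We therefore give each subsurface of the fibre its own copy of the relevant part of the base, with its own cell structure. Doing this for smaller and smaller subsurfaces produces a certificate for an upper bound on $\scl(g)$, made of linearly many pieces of finitely many kinds. The bound it certifies is controlled by local statistics on a graph, and these statistics can be reproduced on a graph of computable size.

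\step{The proof of Theorem~\ref{t:main}.}
One can decide from a presentation of $G$ whether $\sum a_ig_i$ vanishes in $H_1(G;\Q)$. If it does, then $g=\prod g_i^{Na_i}$ lies in $[G,G]$ for all sufficiently divisible $N$, and~\eqref{e:bavard} gives $|\scl(g)-N\scl(\sum a_ig_i)|\leq s/2$. As $N$ can be large, it suffices to compute $\scl(g)$ \emph{with error at most $1$}, for every $g\in[G,G]$. The algorithm will use finitely many constants and finite sets that depend only on $G$.

\step{Step 1: Subsurfaces.}
Cap the boundary components with punctured discs, and regard the marked points as punctures. This gives a surface $S$ of complexity $\xi(S)=3h-3+p+q$. In all cases $G$ is a central extension of a group between $\PMod(S)$ and $\Mod(S)$ by a free Abelian group $A$ of finite rank. A lift of a Dehn twist commutes with every element of $G$ that preserves its curve; for Meyer's extension this holds because surface bundles over the torus have signature zero. The group $G$ is finitely presented. Its word problem is solvable, since once a word is known to be trivial in $\Mod(S)$, a search finds the element of $A$ that it represents. All generating sets will be symmetric and contain $1$, and we fix a finite one for $G$.

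A \emph{domain} is the isotopy class of a connected essential subsurface $Y\subset S$ other than a pair of pants. Its \emph{level} is $\xi(Y)$, or $0$ if it is an annulus. The annuli around $\partial Y$ count as contained in $Y$. Let $H_Y\subset G$ be the preimage of the group generated by the Dehn twists in $Y$. For each element $z$ of a basis of $A$ we add a \emph{formal domain} of level $-1$, with group $\langle z\rangle$, contained in every genuine domain. Choose one domain, called a \emph{model}, in each of the finitely many $G$-orbits. Two different domains of the same level $j\geq0$ either are disjoint or \emph{overlap}, meaning that the boundary of each cuts the other. We use the word disjoint only for different domains.

Let $Y$ be a genuine domain. An element is \emph{supported outside $Y$} if it has a representative that is the identity on $Y$; it then commutes with $H_Y$. Let $\Stab_0(Y)\subset\Stab(Y)$ be the subgroup that fixes each boundary component and each puncture of $Y$. Every element of $\Stab_0(Y)$ is the product of an element of $H_Y$ and one supported outside $Y$. Let $H_Y^\perp$ be the product of the groups $H_V$ over the components $V$ of $S\setminus Y$ of positive complexity. Then $H_YH_Y^\perp$ has finite index in $\Stab(Y)$.

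Let $V$ be a model or one of these components, and let $j$ be a level. Choose a finite generating set of $H_V$. Also choose finitely many domains $kU$, with $k\in G$ and $U$ a model, that represent the $H_V$-orbits of domains of level less than $j$ in $V$. The generators and all elements of these groups $kH_Uk^{-1}$ are the \emph{letters} of $H_V$ at level $j$. They define a word length $|\cdot|_{V,j}$. Similarly, $|\cdot|_j$ is the word length on $G$ defined by its generators together with the groups $H_U$ of the models of level less than $j$.

Fix a complete clean marking $\mu$ of $S$. For a genuine domain $W$ let $d_W$ denote the diameter of the union of two subsurface projections to the curve graph of $W$, as in~\cite{MM2}. Here an element $a\in G$ stands for the marking $a\mu$. We use the following facts, in which $C_0$ is a constant.

\begin{itemize}
\item[(F1)] If $Y$ is a model and $\partial Y$ cuts $W$, then $d_W(1,\partial Y)\leq C_0$. Also $d_W(1,a)\leq C_0$ if $a$ is a generator of $G$, or if $a\in H_U$ for a model $U$ that does not contain $W$. (In the last case either $a$ is supported outside $W$, or both projections are near that of $\partial U$.)
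\item[(F2)] If $D$ and $D'$ overlap, then $\min\{d_D(\partial D',a),d_{D'}(\partial D,a)\}\leq C_0$ for all $a\in G$. This is Behrstock's inequality~\cite{Be}.
\item[(F3)] For a model $Y$ of level $j\geq0$, the orbit map is a quasi-isometry from $(H_Y,|\cdot|_{Y,j})$ to the curve graph of $Y$, which is hyperbolic~\cite{MM1,MM2}.
\item[(F4)] Let $j\geq0$ and let $K$ be sufficiently large. Up to additive and multiplicative constants depending on $K$, the length $|a|_j$ is the sum of those numbers $d_W(1,a)$ that exceed $K$, over all $W$ of level at least $j$. For $j\geq1$ and $a\in H_V$ the same holds for $|a|_{V,j}$, summing over $W\subset V$. See~\cite{MM2} for $j=0$, and~\cite[Theorem 1.11]{Mj} or~\cite[Section 2]{BHS} in general.
\item[(F5)] Stabilizers of multicurves are undistorted in $\Mod(S)$. For every multicurve $\Delta$ there is a marking $\nu$ whose base contains $\Delta$, with $d_W(\mu,\nu)\leq C_0$ for all $W$ not cut by $\Delta$. See~\cite{MM2,BM}.
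\end{itemize}

\begin{lem}\label{l:stab}
There are a finite set $F\subset G$ and a constant $C$ with the following properties. Let $Y$ and $U$ be models of level $j\geq0$, and let $b\in G$.
\begin{itemize}
\item[(a)] If $bY=Y$, then $b=uvk$ with $u\in H_Y$, $v\in H_Y^\perp$ and $k\in F$. If $b\in\Stab_0(Y)$, then $k$ can be chosen to be supported outside $Y$.
\item[(b)] If $bU$ is disjoint from $Y$, then $b=vkuv'$ with $v\in H_Y^\perp$, $k\in F$, $u\in H_U$, $v'\in H_U^\perp$, and $kU$ disjoint from $Y$.
\end{itemize}
In both cases each of $u$, $v$, $v'$ is a product of at most $C(|b|_j+1)$ letters at level $j$ of its group, or of the factors of its group.
\end{lem}

\begin{proof}
(a) Choose $k$ from a finite transversal so that $bk^{-1}\in H_YH_Y^\perp$. If $j=0$, then by (F5) this element is a short word in the letters of the commuting factors, and we collect terms. If $j\geq1$, write it as a product of elements $b_V$ of the factors $H_V$. For a non-annular $W\subset V$ we have $d_W(1,b_V)=d_W(1,bk^{-1})$, so (F4) bounds $|b_V|_{V,j}$. If $b\in\Stab_0(Y)$, then $k\in\Stab_0(Y)$, and we absorb the part of $k$ in $H_Y$ into $u$.

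(b) Up to $\Stab(Y)$ there are finitely many translates of $U$ disjoint from $Y$. So $bU$ lies in the $\Stab(Y)$-orbit of $k_0U$ for some $k_0$ from a finite set. Let $\nu$ be the marking given by (F5) for $\Delta=\partial Y\cup b\partial U$. The group $\Stab(Y)\cap\Stab(k_0U)$ has finitely many orbits on the markings whose base contains $\partial Y\cup k_0\partial U$. Hence there is $a\in G$ with $aY=Y$ and $ak_0U=bU$, such that $a\mu$ is uniformly close to $\nu$ in the marking graph.

The projection of $\nu$ to $W$ is close to that of $b\mu$ if $b\partial U$ cuts $W$, and close to that of $\mu$ otherwise. Thus $d_W(1,a)$ exceeds $d_W(1,b)$ by at most a constant, and (F4) bounds $|a|_j$ linearly in $|b|_j$. Write $a=u_0vk_1$ by (a). As $u_0$ fixes the domains disjoint from $Y$, we have $bU=vk_1k_0U$. Applying (a) to the inverse of $(vk_1k_0)^{-1}b\in\Stab(U)$ gives the result.
\end{proof}

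\step{Step 2: Certificates.}
We consider words in the generators of $G$ and in variables. Each variable has a model $Y$ as its \emph{type}, and has the level of $Y$. The \emph{size} of a word is its number of symbols, and a word without variables is a \emph{constant}. A \emph{system} is a finite list of words, called equations, in which every variable occurs exactly twice, once with each exponent $\pm1$. An \emph{assignment} gives each variable of type $Y$ a value in $H_Y$. An equation \emph{fails} if its value is not $1$, and a \emph{solution} is an assignment under which no equation fails.

For a model $Y$ of level $j$, a \emph{$Y$-letter} is a symbolic letter of $H_Y$ at level $j$. That is, it is one of the chosen generators, or an expression $kx^{\pm1}k^{-1}$, where $kU$ is one of the chosen domains and $x$ is a variable of type $U$. A \emph{$Y$-equation} is a word in $Y$-letters and variables of type $Y$, in which each variable of type $Y$ is cyclically followed by a $Y$-letter. The last condition can always be arranged by inserting the letter $1$.

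We allow four moves on systems.

\emph{Rewriting.} Permute an equation cyclically, or replace a constant subword by one of equal value. Or interchange two adjacent subwords that commute under all assignments, each being constant or of the form $kx^{\pm1}k^{-1}$.

\emph{Cutting.} Replace a subword $P$ by a word $Q$ in constants and distinct new variables, and add the equation $PQ^{-1}$.

\emph{Substitution.} Replace a variable of type $Y$, at both occurrences, by a word in $Y$-letters with distinct new variables. Or replace it by $kx'k^{-1}$, where $x'$ is a new variable of type $Y$ and $k$ belongs to a fixed transversal of $\Stab_0(Y)$ in $\Stab(Y)$.

\emph{Exchange.} Take a set of $Y$-equations that contains both occurrences of each of its variables of type $Y$. Regard them as polygons and glue along these variables. The result is a compact oriented surface $\Sigma$, with all vertices on the boundary and with boundary sides labelled by $Y$-letters. Let $\Sigma'$ be another oriented surface glued from polygons, all of whose sides are labelled by $Y$-letters. Glued sides have mutually inverse labels, and each glued pair is constant or has its own new variable. Suppose we are given a label-preserving bijection between the boundary sides of $\Sigma$ and of $\Sigma'$. The move replaces the polygons of $\Sigma$ by those of $\Sigma'$. Its \emph{cost} is
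\begin{equation}\label{e:cost}
m+c+c'+\big(\chi(\Sigma)-\chi(\Sigma')\big)^+\ .
\end{equation}
Here $c$ and $c'$ are the numbers of components, $m$ is the number of boundary sides whose successors along $\partial\Sigma$ and $\partial\Sigma'$ differ, and $x^+=\max\{x,0\}$. The other moves cost nothing.

An \emph{initial system} for $g$ consists of the boundary words of $t$ triangles. Among their sides, $n\geq1$ are labelled by the constant $g$. The others are paired, and each pair is labelled $xk$ and $(xk)^{-1}$, with its own variable $x$ of type $S$ and a constant $k$. A \emph{certificate} for $g$ is an initial system together with a sequence of moves, ending in a system of constant equations that all hold in $G$. Its \emph{value} is
$$
\frac{t/4+\text{total cost}}{n}\ .
$$
Since the groups $H_Y$ are finitely generated, the solution of the word problem lets us check whether a given text is a certificate.

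\begin{lem}\label{l:sound}
The value of every certificate for $g$ is at least $\scl(g)-1/2$.
\end{lem}

\begin{proof}
Fix a homogeneous $\varphi$ with $D(\varphi)\leq1$. It is a class function, and is at most $1$ in absolute value on commutators. If the failing equations of an assignment have values $r_1,\ldots,r_f$, define its \emph{error} to be $f+|\sum\varphi(r_l)|$. We claim that every assignment after a move yields an assignment before the move whose error is larger by at most twice the cost.

This is clear for rewriting and substitution. For a cut, the old value is a product of conjugates of the two new values. If both of these fail, then undoing the cut lowers $f$ and changes the sum by at most $1$. Otherwise the error is unchanged.

Consider an exchange. We keep the values of all surviving variables, and have to choose those of type $Y$. Let $r_1,\ldots,r_f\in H_Y$ now be the values of the failing polygons of $\Sigma'$. The two successor permutations differ by at most $m$ transpositions. So by attaching at most $m$ trivially labelled bands at boundary vertices of $\Sigma'$ we obtain a surface $\Sigma''$ with the same boundary words as $\Sigma$. Let $\beta_i\in H_Y$ be their values, and let $\gamma$ and $\gamma''$ be the total genera of $\Sigma$ and $\Sigma''$. Then
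$$
2(\gamma''-\gamma)\leq 2c'+m+\chi(\Sigma)-\chi(\Sigma')\ .
$$
The surface $\Sigma''$ shows that, in $H_Y$, a product of one conjugate of each $\beta_i$, one conjugate of each $r_l^{-1}$, and $\gamma''$ commutators is trivial. The factors can be reordered at will by conjugating them. Adding trivial commutators if necessary, we bring the product into the form
$$
s_1\cdots s_c\cdot(\text{conjugates of the }r_l^{-1})\cdot\big((\gamma''-\gamma)^+\text{ commutators}\big)=1\ .
$$
Here $s_a$ is a product of conjugates of the boundary values of the $a$-th component of $\Sigma$, and of as many commutators as its genus.

Remove the interior of one polygon from this component. The expression for $s_a$ defines a flat $H_Y$-bundle on what remains. Trivialize it over the vertices so that the boundary sides of $\Sigma$ have their prescribed values, and read off values for the interior edges. Then only the removed polygon can fail, and its value is conjugate to $s_a$. Since
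$$
\Big|\sum\varphi(s_a)-\sum\varphi(r_l)\Big|\leq c+f+2(\gamma''-\gamma)^+
$$
and $f$ failing equations have been replaced by at most $c$, the error grows by at most $2c+2(\gamma''-\gamma)^+$. This proves the claim.

The final system has error zero, so the initial system has an assignment with error at most twice the total cost. Glue its triangles. A component of genus $\gamma$ contains at least $4\gamma-2$ triangles, and $|\varphi|\leq(2\gamma-1)^+$ on products of $\gamma$ commutators. Applying $\varphi$ to the relation given by each component and summing, we find that $n\varphi(g)$ is at most $t/2+n$ plus the error. Now use~\eqref{e:bavard}.
\end{proof}

It remains to find a certificate of value at most $\scl(g)+1$ whose length is bounded by a number computable from $g$. The least value among all certificates up to that length will then be the required approximation.

\step{Step 3: Isolating the variables of highest level.}
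Elements of $\Stab(Y)$ may permute the boundary components of $Y$. We use colourings to keep such permutations out of the equations. By~\cite[Section 2]{BBF} there is a normal subgroup $\Gamma\subset\Mod(S)$ of finite index that fixes the punctures, acts trivially on $H_1(S;\Z/3)$, and never moves a curve to a different curve disjoint from it. It cannot reverse a curve: a nonseparating curve has nonzero homology class, and the two sides of a separating curve are distinguished by homology or by punctures.

Let $\lambda_0$ assign to every oriented curve and every puncture its $\Gamma$-orbit. A \emph{colouring} is one of the finitely many functions $\lambda_0\circ a$ with $a\in G$. Its restriction to a domain $Y$ is its restriction to the oriented curves and punctures in $Y$, including the boundary curves. Every colouring is injective on the set $\partial^*Y$ of punctures and oriented boundary components of $Y$. For formal domains all conditions on colourings are vacuous.

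A \emph{corner} of an equation is a position between two cyclically consecutive symbols. The \emph{initial corners} of a variable $x$ are the one before $x$ and the one after $x^{-1}$. A \emph{coloured solution} is a solution together with a colouring at every corner, subject to two conditions:
\begin{itemize}
\item passing a symbol of value $a$ changes $\lambda$ into $\lambda\circ a$;
\item the colourings at the two initial corners of a variable of type $Y$ agree on $Y$.
\end{itemize}
Choose a representative in each $\Stab(Y)$-orbit of restrictions of colourings to $\partial^*Y$. A variable of type $Y$ is \emph{normal} if its initial corners carry one of these representatives. Any variable can be made normal by a substitution $x=kx'k^{-1}$.

\begin{lem}\label{l:split}
Consider a coloured solution of a system in which all variables have level at most $j$, and those of level $j$ are normal. By rewriting and cutting, each equation $E$ can be turned into $Y$-equations, for models $Y$ of level $j$, and equations whose variables have level less than $j$. The coloured solution extends to the new system, and the $Y$-letters of these $Y$-equations involve only new variables. The total size of the moves is bounded by a computable function of the size $s$ of $E$.
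\end{lem}

\begin{proof}
If $j=-1$, all variables are central. Collect them by type, rewrite the remaining constant in the basis of $A$, and cut off one equation for each type.

Let $j\geq0$, and call the occurrences of variables of level $j$ in $E$ \emph{slots}. Number them from left to right. Let $p_i$ and $q_i$ be the values of the prefixes ending just before and just after the $i$-th slot. Let $Y_i$ be its type, and put $D_i=p_iY_i=q_iY_i$ and $T=C_0(s+2)$. We claim that if there is a slot, then one of the following holds:
\begin{itemize}
\item[(i)] $d_{D_i}(p_i,q_i)\leq2T+2C_0$ for some $i$;
\item[(ii)] $D_i=D_l$ for some $i<l$, and $D_{i+1},\ldots,D_{l-1}$ are disjoint from $D_i$.
\end{itemize}

Suppose not. We show that $d_{D_i}(q_i,z)\leq T$ for the value $z$ of every prefix ending after the $i$-th slot, and $d_{D_i}(z,p_i)\leq T$ for every prefix ending before it. The two assertions are proved together, by induction on the number of slots in between, and by symmetry we treat only the first. If all the slots in between have domains disjoint from $D_i$, then (F1) gives the bound $C_0s$. Otherwise let $l$ be the first one that does not. As (ii) fails, $D_l$ overlaps $D_i$. By induction $d_{D_l}(q_i,p_l)$ and $d_{D_l}(q_l,z)$ are at most $T$. As (i) fails, (F1) gives $d_{D_l}(\partial D_i,z)>C_0$. By (F1) and (F2),
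$$
d_{D_i}(q_i,z)\leq d_{D_i}(q_i,p_l)+d_{D_i}(p_l,\partial D_l)+d_{D_i}(\partial D_l,z)\leq C_0s+2C_0=T\ .
$$
This completes the induction. But the empty prefix and the whole word both have value $1$, so $d_{D_1}(p_1,q_1)\leq2T$. This contradiction proves the claim.

In case (i), (F3) expresses the value of the slot as a product of letters of $H_{Y_i}$, whose number is bounded linearly in $s$. A cut replaces the slot by the corresponding word of $Y_i$-letters and creates a $Y_i$-equation.

In case (ii), we move the $i$-th slot $x$, of type $Y$, to the right. Suppose that it begins a subword $xby$, where $y$ is the next slot, of type $U$, and $bU$ is disjoint from $Y$. The length $|b|_j$ is at most the size of the word $b$. A cut replaces $b$ by the word $vkuv'$ of Lemma~\ref{l:stab}(b), and creates an equation of lower level. Rewriting then gives
$$
x\,vkuv'\,y\ \longrightarrow\ v\,(kuyk^{-1})\,x\,kv'\ .
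$$
Colourings are carried along: the corners outside the affected subword keep theirs, and these determine the others. A cut gives the same colouring to both initial corners of each new variable. In the interchanges, a variable passes only elements supported outside its domain. So the solution remains coloured, and the slots remain normal and keep their domains.

Eventually we reach a subword $xbx'$, where $x'$ was the $l$-th slot, $b$ contains no slot, and $bY=Y$. By normality the colourings on the two sides of $b$ agree on $\partial^*Y$. Since they are injective there, $b\in\Stab_0(Y)$. Use Lemma~\ref{l:stab}(a) and a cut to replace $b$ by $uvk$, and rewrite the subword as $xux'vk$. A further cut replaces $xux'$ by a single normal slot and creates a $Y$-equation.

In both cases the number of slots in the remaining word has dropped, and all sizes have grown by a computably bounded amount. We repeat until no slot is left.
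\end{proof}

\step{Step 4: Surfaces of linear area.}
Fix a model $Y$ of level $j$, and write $H=H_Y$ and $|\cdot|=|\cdot|_{Y,j}$. The corresponding Cayley graph is hyperbolic by (F3), or is a line if $Y$ is formal. Choose an integer $\delta\geq1$ for which its triangles are $\delta$-thin and its Gromov products satisfy the four-point inequality. Let $H^+\subset H$ be the subgroup that preserves the restriction of a colouring to $Y$. All colourings have the same level sets, so $H^+$ does not depend on the colouring. It is normal and of finite index.

\begin{lem}\label{l:conj}
For every $r$ there is an $R$ such that, if $a\in H^+$ and $k\in H$ satisfy $|a|,|k^{-1}ak|\leq r$, then $k^{-1}ak=k'^{-1}ak'$ for some $k'\in H^+k$ with $|k'|\leq R$.
\end{lem}

\begin{proof}
If $a$ is central, take $k'$ from a finite transversal. Otherwise $j\geq1$, and $a$ induces a nontrivial pure mapping class of $Y$, with its boundary components regarded as punctures. Since $a$ preserves colours, it acts trivially on $H_1(\bar Y;\Z/3)$, where $\bar Y$ is the closed-up surface. If it had finite order, it would act trivially on integral homology by Serre's lemma. A periodic representative would then have exactly $\chi(\bar Y)$ fixed points by the Lefschetz formula, which is fewer than the number of punctures. So it has infinite order.

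Let $o$ be a base vertex of the curve graph of $Y$. The element $a$ moves both $o$ and $ko$ by at most some $r'$ depending only on $r$. By (F3) it is enough to bound $d(o,a^iko)$ for some $i$, and to take $k'=a^ik$.

If $a$ is pseudo-Anosov, its translation length has a positive lower bound depending only on $Y$, by~\cite{MM1}. So a uniform power of $a$ has a uniform quasi-axis, which it translates by a bounded amount. Both $o$ and $ko$ lie at bounded distance from this axis, and the assertion follows.

Otherwise $a$ is elliptic. An elliptic isometry that moves both ends of a geodesic by at most $D$ moves the points at distance at least $D$ from the ends by at most a constant $\kappa$, depending only on the hyperbolicity constant. The action on the curve graph is acylindrical, by~\cite{Bow}, or by an elementary argument for the Farey graph. So there are $N$ and $D'$ such that at most $N$ mapping classes move each of two points at distance at least $D'$ by at most $\kappa$. Applying this to $1,a,\ldots,a^N$ gives $d(o,ko)\leq2Nr'+D'$.
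\end{proof}

A \emph{band} of length $K$ and width $w$ in a geodesic polygon is a pair of unit speed segments $\alpha,\beta$ on distinct sides, both parametrized by $[0,K]$, with $d(\alpha(\tau),\beta(\tau))\leq w$ for all $\tau$. We require that $\alpha$ follows the orientation of the polygon and $\beta$ runs against it.

\begin{lem}\label{l:band}
There is an integer $w$, depending only on $\delta$, such that for every $K$ there is a $C$ for which every geodesic $m$-gon of perimeter greater than $Cm$ has a band of length $K$ and width $w$.
\end{lem}

\begin{proof}
Consider nonempty cyclically ordered families of segments $[x_i,y_i]$, lying on distinct sides and oriented like the polygon. Put $\ell_i=d(x_i,y_i)$ and $J_i=d(y_i,x_{i+1})$, and choose a family maximizing $\sum(\ell_i-2J_i-C)$. The family of all sides shows that the maximum is positive, so there are at least two segments. Deleting a segment increases the sum by at least $C-3\ell_i$, so $\ell_i\geq C/3$. Let $\theta_i=(x_i|x_{i+1})_{y_i}$. Moving $y_i$ back by $\theta_i$ increases the sum by at least $\theta_i-2\delta$, so $\theta_i\leq2\delta$. In the same way $(y_i|y_{i+1})_{x_{i+1}}\leq2\delta$.

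Suppose that there is no band. We claim that $(x_i|y_{i+1})_{x_{i+1}}\leq K+5\delta$. If $J_i>5\delta$, then $(x_i|y_i)_{x_{i+1}}=J_i-\theta_i>3\delta$, and the four-point inequality gives the bound $3\delta$. If $J_i\leq5\delta$ and the claim fails, then the initial parts of $[y_i,x_i]$ and $[x_{i+1},y_{i+1}]$ form a band of length $K$, whose width depends only on $\delta$.

Now $(y_{i+1}|x_{i+2})_{x_{i+1}}=\ell_{i+1}-\theta_{i+1}\geq C/3-2\delta$. For large $C$ the four-point inequality gives $(x_i|x_{i+2})_{x_{i+1}}\leq K+6\delta$, while $d(x_i,x_{i+1})\geq C/3-2\delta$. By induction $(x_0|x_{i+1})_{x_i}\leq K+7\delta$, and $d(x_0,x_i)$ is strictly increasing. This is impossible for a periodic sequence.
\end{proof}

After enlarging $w$ we may assume that bands begin and end at vertices. A \emph{labelled surface} is a compact connected oriented surface with nonempty boundary and a cell structure. Its oriented edges are labelled by elements of $H$, and its vertices by restrictions of colourings to $Y$. We require that the product around each $2$-cell is trivial, that an edge labelled $a$ leads from $\lambda$ to $\lambda\circ a$, and that the boundary labels are letters. Its \emph{area} is the total number of sides of its $2$-cells.

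\begin{lem}\label{l:area}
There is a constant $C$ such that for every labelled surface $\Sigma$ there is a labelled surface $\Sigma'$, of the same genus and with the same labelled boundary, in which all labels are letters, all $2$-cells have at most $C$ sides, and the area is at most $C$ times that of $\Sigma$.
\end{lem}

\begin{proof}
Among the labelled surfaces with this genus and boundary, minimize first the total length of the interior labels, and then the number of edges. There is only one $2$-cell, since an edge between different cells can be deleted. Likewise no interior vertex has valence less than three. So there are at most $3(1-\chi(\Sigma))$ interior edges. Spelling the labels by geodesic words, we obtain from the $2$-cell a geodesic $m$-gon in the Cayley graph, with $m$ bounded linearly in the area of $\Sigma$.

Put $K_1=2w+1$, take $R$ from Lemma~\ref{l:conj} for $r=w+K_1$, and let $K>K_1+R$ be an integer. We claim that there is no band $(\alpha,\beta)$ of length $K$ and width $w$. Both its segments would lie on interior edges, since boundary labels have length at most one.

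Suppose first that it has a sub-band of length $K_1$ whose two segments have disjoint interiors in the surface. Subdivide the edges at their endpoints, and draw two disjoint arcs across the $2$-cell at the ends of the sub-band. Their labels have length at most $w$. They cut out a quadrilateral that lies on just one side of the first segment, so we can delete that segment. The total length drops by at least $K_1-2w$, a contradiction.

Otherwise $\alpha$ and $\beta$ lie on the two sides of one edge. As the surface is oriented, they run along this edge in the same direction, and they are shifted by less than $K_1$. Let $k$ be the label of their common part, so that $|k|>R$. The boundary word of the $2$-cell has the form $kPk^{-1}P'$, where $P'$ and $P$ have values $a^{-1}$ and $k^{-1}ak$, both of length at most $r$. Since $P'$ labels a loop in the surface, $a\in H^+$. Replacing $k$ by the element $k'$ of Lemma~\ref{l:conj} preserves the relation and the colourings, and shortens the edge. This is again a contradiction.

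By Lemma~\ref{l:band} the perimeter is therefore bounded linearly in $m$. Subdivide the edges into letters. In a hyperbolic graph there is an $\ell\geq2$ such that every closed path of more than $\ell$ letters has a subpath of $\ell$ letters that is not geodesic. Cut it off by a chord of $\ell-1$ letters, using the letter $1$ for padding. The remaining polygon has one side fewer. Repeating this produces $\Sigma'$.
\end{proof}

\step{Step 5: A certificate of linear size.}
From now on \emph{bounded} means bounded by a number computable from the word $g\in[G,G]$. For instance $\scl(g)$ is bounded, since a search finds some expression of $g$ as a product of commutators.

Choose $n\geq3$ with $\cl(g^n)\leq n(\scl(g)+1/4)$; no bound on $n$ is claimed. Triangulate the polygon of this relation by diagonals, using $n$ sides for $g^n$. Write the labels of the other sides and of the diagonals as $xk$, with $x\in H_S$ and $k$ in a fixed finite transversal. This gives an initial system with a solution, and
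\begin{equation}\label{e:top}
\frac{t}{4n}\leq\scl(g)+\frac12\ .
\end{equation}
Take one copy of each triangle for each colouring of one of its corners, and pair the sides so that the colourings match. This multiplies $t$ and $n$ by the same factor and makes the solution coloured. We keep the notation $t$ and $n$.

We now descend through the levels $j=\xi(S),\ldots,-1$. Suppose that we have a coloured solution of a system whose variables have level at most $j$, whose equations have bounded size, and whose number of equations is at most a bounded multiple of $n$. Make the variables of level $j$ normal, and apply Lemma~\ref{l:split} to every equation. For each model $Y$ of level $j$, the $Y$-equations glue together to a disjoint union of labelled surfaces. Apply Lemma~\ref{l:area} to each component. The total area $\sigma_Y$ of the old and new surfaces is at most a bounded multiple of $n$. So there is a bounded integer $L=L_Y\geq1$ with
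\begin{equation}\label{e:L}
\frac{4\sigma_Y}{L}\leq\frac{n}{4N_0}\ ,
\end{equation}
where $N_0$ is the number of models.

Let $\Sigma$ be the union of the components with at least $L$ boundary sides, and let $\Sigma'$ be the union of their replacements. Exchange $\Sigma$ for $\Sigma'$. For each new polygon, extend the colouring of $Y$ at one corner to a colouring of $S$. This gives a coloured solution, because the domains of $Y$-letters lie in $Y$.

A component with fewer than $L$ boundary sides has bounded area, and so does its replacement. We can list the combinatorial types of such pairs, and find for each a piecewise linear homeomorphism that is the identity on the boundary. Under it, every interior edge of the old component is homotopic, relative to its endpoints, to an edge path of bounded length in the new one. Substitute the word of $Y$-letters along this path for the variable of the edge, with a new variable for each nonconstant letter. The labels of the new surface again give a coloured solution.

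All variables of level $j$ have now disappeared, and the hypothesis holds for $j-1$. At the end we have a certificate.

We organize it into a graph $X$. Call an equation \emph{primary} if it is an initial triangle or is introduced by an exchange. Every equation descends from a unique primary one by rewriting, cutting and substitution. A primary equation together with its descendants is a \emph{tile}. The tiles are the vertices of $X$. There is an edge for each pair of glued sides of initial triangles, and for each interior edge of a surface $\Sigma'$. There is also an edge for each boundary side of $\Sigma'$, joining its tile to the tile that contains the corresponding side of $\Sigma$. An edge \emph{carries} the variable in its label, and all variables later substituted for it. By construction, the two occurrences of a variable always lie within one tile, or at the two ends of an edge that carries it.

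Number the half-edges at each tile. The \emph{type} of a tile records, up to renaming variables, its equations, the moves performed on them at each level, and the sides and variables belonging to each half-edge. The two ends of an edge are recorded separately, even if they lie in the same tile. A type has a description of bounded length, and the number of tiles is at most a bounded multiple of $n$.

Now let $X'$ be any finite graph of tiles in which every edge joins two half-edges in the same way as some edge of $X$, that is, with the same types and numbers. Provided that some side is labelled $g$, it also defines a certificate. Indeed, rewriting and cutting take place within tiles, the substitutions at the two ends of an edge agree, and a variable disappears in an exchange at one end exactly if it does so at the other. The edges provide the gluings and bijections needed for the exchanges. The surfaces in these exchanges may have a different topology, but this only affects the cost.

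\step{Step 6: A certificate of bounded size.}
Consider finite graphs with a given bound on the degree, with numbered half-edges at each vertex, and with vertex labels from a given finite set. The \emph{$r$-type} of a vertex is the labelled ball of radius $r$ around one of its lifts to the universal cover.

\begin{lem}\label{l:sample}
From these data, $r\geq1$ and a rational $\eta>0$, one can compute an $M$ with the following property. For every such graph $Z$ there is another one, with at most $M$ vertices and girth greater than $2r$, all of whose $r$-types occur in $Z$, and in which the frequency of each $r$-type is within $\eta$ of its frequency in $Z$.
\end{lem}

\begin{proof}
An $r$-type and a half-edge at its centre determine an ordered pair: the $(r-1)$-type and half-edge number at this end of the edge, and those at the other end. In a finite graph each pair occurs as often as its reverse. These linear equations cut out a rational polytope in the simplex of frequency vectors. Compute a finite set of rational points that is $\eta$-dense in each face, and approximate the vector of $Z$ within the smallest face containing it.

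For each of these points, clear denominators, double, and take that many vertices of each $r$-type. Match every half-edge with one that has the reverse pair. By induction on the radius, each vertex of the resulting graph has its prescribed $r$-type. Finally, find a finite cover of girth greater than $2r$; it exists because free groups are residually finite. Let $M$ be the largest size of these finitely many graphs.
\end{proof}

The lemma does not preserve cycles, whereas the cost~\eqref{e:cost} depends on them. So we first express most of the relevant cycles as null-homotopic paths in a subgraph of $X$.

Consider the exchange of $\Sigma$ for $\Sigma'$ belonging to a model $Y$, and let $\sigma\leq\sigma_Y$ be the sum of their areas. Each vertex $v$ of $\Sigma'$ gives a closed path $\ell_v$ in $X$. If $v$ is interior, go around $v$ through the polygons of $\Sigma'$. If $v$ is on the boundary, go around $v$ in $\Sigma'$ from one boundary side to the next, cross to $\Sigma$, go back around $v$ there, and cross to $\Sigma'$ again. The path $\ell_v$ uses the edges of $X$ that correspond to the edges of $\Sigma'$ at $v$, once for each incidence. In addition it uses at most one edge that existed before the level of $Y$ was treated.

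Choose a maximal set of vertices at mutual distance greater than $2L$ in the $1$-skeleton of $\Sigma'$. Every component has at least $L$ vertices, and so does every ball of radius $L$. Hence this set has at most $\sigma/L$ elements. Call its elements, and the vertices of valence greater than $L$, \emph{exceptional}. There are at most $3\sigma/L$ exceptional vertices, and every vertex is within distance $2L$ of one. Call the other vertices \emph{ordinary}.

For each ordinary $v$ choose an edge $e_v$ of $\Sigma'$ that leads from $v$ closer to the exceptional set. These edges are distinct. The path $\ell_v$ uses $e_v$ exactly once, and any other chosen edge of $\Sigma'$ that it uses belongs to a vertex farther from the exceptional set. Delete $e_v$ from $X$, and replace it by the rest of $\ell_v$, beginning with the most distant vertices. Do this for all exchanges, in the order in which they were performed. We obtain a subgraph $Z\subset X$ containing all tiles. Every deleted edge is replaced by a path in $Z$ of length at most $\rho$, where $\rho\geq1$ is bounded, because the recursion has bounded depth and branching. After these replacements $\ell_v$ is null-homotopic in $Z$ for every ordinary $v$.

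Mark one polygon corner of $\Sigma'$ at each ordinary vertex. Label each tile by its type and its marked corners. For each of its deleted half-edges, also record the replacing path, as a sequence of half-edge numbers, and the number of the opposite half-edge. These labels have bounded length. Apply Lemma~\ref{l:sample} to $Z$ with $r=\rho(\max L_Y+2)$ and with $\eta$ to be chosen, and call the result $Z'$. In $Z'$ each recorded path ends at a tile where the reverse path is recorded. Joining the corresponding half-edges gives a graph $X'$ as in Step 5.

For each tile of $X'$ choose a tile of $X$ whose $r$-type in $Z$ is the same. Paths of length at most $\max L_Y+1$ starting at these two tiles correspond, and meet the same labels. Such a path closes up in $X'$ if its replacement in $Z$ is null-homotopic. By the girth condition, two such paths with different endpoints in $X$ have different endpoints in $X'$.

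We estimate the cost of the exchange for $Y$ in $X'$, now using $\Sigma$, $\Sigma'$ and $\sigma$ for the objects belonging to $X'$. In $X$, from every polygon of either surface one can reach at least $L$ different sides by crossing at most $L$ interior edges. The same is then true in $X'$, so $c+c'\leq\sigma/L$. Let $V_\partial$ and $V_\circ$ be the numbers of marked corners of boundary and of interior type. The paths $\ell_v$ through them close up, and each passes just one marked corner of $\Sigma'$. Hence at least $V_\partial$ boundary sides have the same successor in $\Sigma$ and $\Sigma'$, and $\Sigma'$ has at least $V_\circ$ interior vertices. If $\Sigma'$ has $B$ boundary sides, $E'$ edges and $F'$ polygons, then the cost is at most
\begin{equation}\label{e:local}
(B-V_\partial)+\frac{\sigma}{L}+\big(\chi(\Sigma)-B-V_\circ+E'-F'\big)^+\ .
\end{equation}

Every count in~\eqref{e:local} is a linear function, with bounded coefficients, of the numbers of tiles with each label. This includes $\chi(\Sigma)$, which is the number of polygons minus the number of interior edges, since all vertices of $\Sigma$ are on the boundary. The numbers $t$ and $n$ are such linear functions as well.

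In $X$ itself the two surfaces are homeomorphic. There~\eqref{e:local} equals $\sigma/L$ plus the number of exceptional vertices, and so is at most $4\sigma_Y/L$. Add $t/4$ to the sum of~\eqref{e:local} over all models, and divide by $n$. By~\eqref{e:top} and~\eqref{e:L}, for $X$ the result is at most $\scl(g)+3/4$. This ratio depends only on the frequencies of the labels. The number of tiles of $X$ is at most a bounded multiple of $n$, so we can compute from $g$ an $\eta$ for which the denominator stays positive and the ratio changes by at most $1/4$ on passing to $X'$.

Thus $X'$ defines a certificate of value at most $\scl(g)+1$. It has a bounded number of tiles, each with a description of bounded length, so its length is bounded. The algorithm computes this bound, lists all certificates for $g$ up to that length, and returns their least value. By Lemma~\ref{l:sound} the output lies between $\scl(g)-1/2$ and $\scl(g)+1$. Theorem~\ref{t:main} is proved.\qed

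\begin{rem}
Several ingredients have precedents. The use of Behrstock's inequality in Lemma~\ref{l:split} follows Clay, Leininger and Mangahas~\cite{CLM}. Lemma~\ref{l:conj} is a variant of Maher's bound for the relative length of conjugators~\cite{Ma}. Lemmas~\ref{l:band} and~\ref{l:area} adapt Ol'shanskii's arguments on polygons and surface diagrams over hyperbolic groups~\cite{Ol1,Ol2}. Lemma~\ref{l:sample} is an effective form of an argument of Bowen~\cite{Bo} and Elek~\cite{El}. The deletion of edges in Step 6 resembles the use of spanning forests to prove treeability in~\cite{CGMT}.
\end{rem}

\begin{rem}
We obtain an algorithm for each surface. We have not estimated the constants in (F1)--(F5) or in Lemma~\ref{l:conj}, and we claim neither uniformity in the genus nor a practical running time. The theorem gives no closed formula for the numbers in Corollary~\ref{c:main}(3), and does not say whether they are rational.
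\end{rem}

\begin{rem}
Unlike the vanishing criterion of~\cite{BBF}, our proof does not cover arbitrary subgroups of finite index. It uses the fact that an element of $\Stab_0(Y)$ can be split, within $G$, into parts supported inside and outside $Y$. This can fail in a subgroup.
\end{rem}

\end{document}
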